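\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bg}{\mathbf{g}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\pos}{\mathsf{pos}}\newcommand{\Syn}{\mathsf{Syn}}
\newcommand{\PP}{\mathsf{P}}\newcommand{\EE}{\mathsf{E}}

\title{Correcting Multiple Bursty/Localized Errors:\\ A Constant Factor Below the Gilbert--Varshamov Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
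\maketitle

\begin{abstract}
The optimal redundancy for one burst of at most $t$ deletions, or one $t$-localized deletion, is now known up to an additive constant. For $k$ such errors even the leading term is open. The sphere-packing bound is $k\log n$, the Gilbert--Varshamov argument gives $2k\log n$, and the best published upper bound has leading term $(2k-1)\log n$. Thus the known cost per error tends to $2\log n$ as $k$ grows.

We show that this cost can be lowered by a constant factor. For every $t$ there is $c>0$ such that, over every fixed alphabet and for all $k=n^{o(1)}$, there are codes of length $n$ and redundancy at most $(2-c)k\log n$ that correct $k$ bursts of at most $t$ deletions, or $k$ $t$-localized deletions. The errors may have different lengths and may overlap. With $c$ also depending on the alphabet, the same bound holds for $k$ arbitrary $t$-substring edits. The codes are unions of BCH-type clusters around random centres. The main new ingredient is a sparse random checksum that is negatively correlated on pairs of edits that are themselves one edit apart. The proof is probabilistic, and the constant it gives is very small.
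\end{abstract}

\section{Introduction}
A burst of deletions removes consecutive symbols from a sequence, and a localized deletion removes some of the symbols in a short window. Both are special cases of a $t$-substring edit, which replaces at most $t$ consecutive symbols by at most $t$ symbols. The basic question for each model is how much redundancy is needed to correct $k$ errors in a sequence of length $n$. Throughout, the alphabet size $q$ and the window length $t$ are fixed.

For $k=1$ the subject goes back to Levenshtein \cite{Lev66,Lev67}. A series of constructions, including \cite{Schoeny,Lenz,Bitar}, led to the position-estimation code of Ye, Sun and Ge \cite{YSG}. It corrects one burst of at most $t$ deletions, or one $t$-localized deletion, with redundancy $\log n+(t-1)\log\log n+O(1)$ for a range of $q$ and $t$. Ye and Ge \cite{YG} then obtained $\log n+O(1)$ for all $q$ and $t$, which is optimal. They also obtained $\log n+O(\log\log n)$ for one substring edit.

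For several errors the gap is in the leading term. For fixed $k$, a code for any of these models corrects $k$ deletions, so it needs $k\log n-O(1)$ redundant bits \cite{Lev66}. The Gilbert--Varshamov (GV) argument gives $2k\log n+O(1)$; see \cite{YG} for substring edits and \cite{WKYD} for bounds on multiple bursts. For ordinary deletions, Alon \textit{et al.} \cite{Alon} improved the GV code size by a logarithmic factor. En Gad \cite{EnGad} recently lowered the leading coefficient to $2k-1$ for all substring edits of bounded length. For ordinary edits, there are now efficient codes at the GV bound \cite{GSY} and explicit codes with coefficient $2k-1$ \cite{Explicit}.

In all of these bounds the saving over GV does not grow with $k$. It is therefore natural to ask whether $2\log n$ is the true asymptotic price of a burst. We show that it is not. Our contributions, valid for all $k=n^{o(1)}$, are:
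\begin{itemize}
\item codes with redundancy at most $(2-c)k\log n$ that correct $k$ bursts of at most $t$ deletions, or $k$ $t$-localized deletions, where $c=2^{-O(t^2)}$ depends on neither $k$ nor $q$;
\item codes with redundancy at most $(2-c)k\log n$ that correct $k$ arbitrary $t$-substring edits, where $c>0$ depends only on $q$ and $t$. This includes multiple bursts of substitutions, and mixtures of insertions, deletions and substitutions over any fixed alphabet.
\end{itemize}
These are existence results. We do not determine the optimal coefficient, and we do not give efficient encoders or decoders.

\subsection{Comparison}
\subsubsection{the bound} Our bound improves on \cite{EnGad} when $k>1/c$, and the code size then grows by a factor $n^{ck-1}$. Our construction covers all $k$ above a constant. For the remaining values we quote \cite{EnGad,YG}.

\subsubsection{the method} Codes for one error usually locate it first and then repair it locally. The proof in \cite{EnGad} hashes substring counts and two-colours the remaining conflicts. We instead build the code from clusters. A cluster consists of sequences obtained from a centre $\bz$ by about $n^{1-s}$ well-separated edits, where $s$ is a small constant. Applying $2k$ typical further edits enlarges this family by a factor of only about $n^{2ks}$. Hence clusters can be kept apart cheaply.

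A member of a cluster is described by a set of edits of $\bz$, and a binary BCH code corrects changes in this set at a cost of $\log n$ per element. The difficulty is that one channel error can change two elements. For example, one more deletion turns a burst of length one into a burst of length two. So BCH codes alone return the GV coefficient.

We use a BCH code that is slightly too weak. It leaves only conflicts in which nearly every error exchanges one edit for a neighbouring edit. A sparse random checksum removes these conflicts. It is negatively correlated on neighbouring edits, so it is almost uniform on the remaining conflicts. On $2k$ unrelated edits, however, it is concentrated on a polynomially small fraction of its range. Clusters can therefore be placed more densely, and this is the source of the gain.

Several ingredients have classical antecedents. Carving a graph by random balls is familiar from \cite{LS}, and Gallager \cite{Gallager} analysed the bias of sparse checks. Assigning negatively correlated vectors to adjacent vertices is the idea of vector colouring \cite{KMS}. Excluding long periodic substrings is standard for deletion codes.

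Section~\ref{sec_pre} fixes notation and states the result. Section~\ref{sec_aux} describes clusters and the two checksums. Section~\ref{sec_code} constructs the codes, and Section~\ref{sec_con} concludes.

\section{Preliminary}\label{sec_pre}
Let $\Sigma_q=\{0,\ldots,q-1\}$. We write $|\bx|$ for the length of a sequence $\bx$, and $\bx_{[i,j]}=x_i\cdots x_j$. Logarithms are to base $2$, and $\ln$ is the natural logarithm. The redundancy of $\cC\subseteq\Sigma_q^n$ is $\rho(\cC)=\log(q^n/|\cC|)$.

\begin{definition}
A \emph{$t$-substring edit} turns $\ba\bu\ba'$ into $\ba\bv\ba'$, where $\bu\ne\bv$ and $|\bu|,|\bv|\le t$. It is \emph{length-changing} if $|\bu|\ne|\bv|$.
\end{definition}

We treat two models together. In \emph{Model I} an edit means a length-changing $t$-substring edit. In \emph{Model II} it means any $t$-substring edit. Let $d(\bx,\by)$ be the least number of successive edits that turn $\bx$ into $\by$. In both models the reverse of an edit is an edit. Hence a code whose distinct codewords satisfy $d(\bx,\bx')>2k$ corrects $k$ edits. Put
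\[
K=\begin{cases}(2t+1)(3t+2)&\text{in Model I},\\ (2t+1)(3t+2)q^{t+1}&\text{in Model II},\end{cases}
\qquad c=2^{-600K}.
\]

\begin{theorem}\label{thm_main}
Fix $q\ge2$, $t\ge1$ and one of the two models. Let $k=k(n)\ge1$ satisfy $k=n^{o(1)}$. For all sufficiently large $n$ there is a code $\cC\subseteq\Sigma_q^n$ that corrects $k$ edits and has
\[
\rho(\cC)\le(2-c)k\log n .
\]
\end{theorem}

From now on $n$ is sufficiently large, and $A\lesssim B$ means $A\le n^{o(k)}B$. This notation absorbs factors $(k\log n)^{O(k)}$. In particular, for $h\le2k$, the number of sequences within distance $h$ of a given $\bx\in\Sigma_q^n$ is $\lesssim n^h$. Set
\[
P=2(k+1)t,\qquad L=P+\lceil2\log n\rceil,\qquad D=8L(2k+2t+3).
\]
A sequence $\bu$ has \emph{period} $p\ge1$ if $u_i=u_{i+p}$ whenever both symbols are defined. A sequence that occurs in another one at two positions differing by $p$ has period $p$. Call $\bx$ \emph{aperiodic} if none of its substrings of length $L$ has a period at most $P$. By the union bound, the fraction of $\Sigma_q^n$ that is not aperiodic is at most $nPq^{-(L-P)}\le P/n\le1/2$.

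\begin{lemma}\label{lem_blocks}
If $d(\bx,\bx')\le2k$, then there are factorizations
\begin{equation}\label{eq_blocks}
\bx=\ba_0\bu_1\ba_1\cdots\bu_m\ba_m,\qquad \bx'=\ba_0\bu'_1\ba_1\cdots\bu'_m\ba_m
\end{equation}
and positive integers $\omega_i$ with $\sum_i\omega_i\le2k$, such that $1\le d(\bu_i,\bu_i')\le\omega_i$ and $|\bu_i|,|\bu'_i|\le\omega_it$.
\end{lemma}
\begin{IEEEproof}
Start with $m=0$ and apply the edits one at a time. Merge the substring removed by the next edit with all current factors $\bu_i'$ that it overlaps or touches. Give the merged pair the sum of their weights plus one. Its source side gains at most $t$ symbols of $\bx$, and its target side gains at most $t$ new symbols. At the end, absorb each pair with $\bu_i=\bu_i'$ into the common factors.
\end{IEEEproof}

We call $(\bu_i,\bu_i')$ a \emph{block} of \emph{weight} $\omega_i$. We fix one such factorization for each pair $(\bx,\bx')$, with no blocks if $\bx=\bx'$.

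\section{Auxiliary Results}\label{sec_aux}
\subsection{moves, centres and leaves}
It is convenient to describe clusters by operations whose number does not depend on the sequence. A \emph{move} on $\by$ at position $p$ replaces the \emph{window} $\by_{[p,p+t]}$ by a sequence $\bv$ with $1\le|\bv|\le2t+1$ and $v_1\ne y_p$. There are exactly $M=q^{2t+1}-1$ moves at each position, and each changes the length by at most $t$. A set $F$ of moves is \emph{spaced} if its positions lie in $[D,|\by|-D]$ and differ pairwise by at least $D$. We write $\by[F]$ for the result of making all moves in $F$ simultaneously.

Let $r=\lceil n^{1-s}\rceil$. The parameter $s\le1/2$ is chosen in Section~\ref{sec_code} and is bounded below by a positive constant. Thus $rD=o(n)$ and $k=o(r)$. Every sequence of length $m$ has exactly
\begin{equation}\label{eq_N}
N_i(m)=M^i\binom{m-2D+1-(i-1)(D-1)}{i}
\end{equation}
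spaced sets of size $i$. Put $N=N_r(n)$.

\begin{lemma}\label{lem_count}
Let $0\le h\le2k$.
\begin{enumerate}[$(i)$]
\item If $m\le n+2kt$, then $N_{r+h}(m)\lesssim Nn^{sh}$.
\item For a sequence of length $n$, the number of spaced sets of size $r$ that use $h$ prescribed positions is $\lesssim Nn^{-sh}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Let $i\le r+2k$. At length $n$, a spaced set of size $i-1$ can be extended by one move in at least $Mn/2$ and at most $Mn$ ways. So $Mn/(2i)\le N_i(n)/N_{i-1}(n)\le Mn/i$. By \eqref{eq_N}, $N_i(m)$ is nondecreasing in $m$, and $N_i(m+1)\le2N_i(m)$ for $m\ge n$. This proves (i). The number in (ii) is at most $M^hN_{r-h}(n)\le N(2r/n)^h$.
\end{IEEEproof}

\begin{definition}
A \emph{lift} is a pair $(\bx,F)$, where $\bx\in\Sigma_q^n$ is aperiodic and $F$ is a spaced set of $r$ moves on $\bx$. Its \emph{centre} is $\bz=\bx[F]$. A \emph{leaf} of $\bz$ is a sequence $\be$ obtained from $\bz$ by replacing a substring $\bv$, $1\le|\bv|\le2t+1$, by a sequence $\bu$ with $|\bu|=t+1$ and $u_1\ne v_1$. The \emph{position} $\pos(\be)$ is the first index at which $\be$ and $\bz$ differ.
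\end{definition}

A leaf determines its replacement, since $\bv$ starts at $\pos(\be)$ and $|\bv|=t+1+|\bz|-|\be|$. For a spaced set $G$ on any sequence $\by$, undoing one move in $\by[G]$ gives a leaf of $\by[G]$. Let $E(\by,G)$ be the set of these $|G|$ leaves. Their positions differ pairwise by more than $3L$. Together, $\by[G]$ and $E(\by,G)$ determine $\by$ and $G$.

The \emph{type} of a leaf $\be$ is the pair $(\pos(\be),|\be|)$ in Model I, and is $\be$ itself in Model II. In both models, leaves at distance one have different types. Two types are \emph{neighbours} if they are the types of two leaves at distance one. We order the types by position, breaking ties arbitrarily. Inside a long run a type can have many neighbours, but few of them come later in this order.

\begin{lemma}\label{lem_types}
For every centre $\bz$, each type has at most $K$ later neighbours. The positions of neighbours differ by at most $3L$.
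\end{lemma}
\begin{IEEEproof}
Let $\be,\be'$ be leaves with $d(\be,\be')=1$ and $p=\pos(\be)\le p'=\pos(\be')$. We claim that $\be'$ ends with $\bz_{[p+2t+1,|\bz|]}$. If $p=p'$, this follows from the definition of a leaf. If $p<p'$, then $\be$ and $\be'$ first differ at index $p$. The edit from $\be$ to $\be'$ therefore leaves $\be_{[p+t+1,|\be|]}$ untouched, and this suffix ends with $\bz_{[p+2t+1,|\bz|]}$. The claim follows.

Put $\Delta=|\be'|-|\bz|\in[-t,t]$. By the claim, $e'_j=z_{j-\Delta}$ for $p+3t<j\le|\be'|$. Hence either $p'\in[p,p+3t]$, or $p'$ is the least $j>p+3t$ with $z_j\ne z_{j-\Delta}$. Given $p$, there are thus at most $(2t+1)(3t+2)$ possible pairs $(p',|\be'|)$. Each pair belongs to at most $q^{t+1}$ leaves. This proves the first assertion.

If $p'>p+3t$, then $\Delta\ne0$ and $\bz_{[p+3t+1,p'-1]}$ has period $|\Delta|$. Write $\bz=\bx[F]$ for a lift $(\bx,F)$. Every substring of $\bz$ of length $2L+2t+1$ meets at most one replacement, so it contains $L$ consecutive symbols of $\bx$. Since $\bx$ is aperiodic, $p'-p\le2L+5t+1\le3L$.
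\end{IEEEproof}

\subsection{two lifts with the same centre}
Let $E,E'$ be sets of leaves of one centre. An \emph{exchange} is a pair $\be\in E\setminus E'$, $\be'\in E'\setminus E$ with $d(\be,\be')=1$, such that the position of every other leaf in $E\triangle E'$ differs from both $\pos(\be)$ and $\pos(\be')$ by more than $3L$. Distinct exchanges are disjoint, by Lemma~\ref{lem_types}.

\begin{lemma}\label{lem_same}
Let $(\bx,F)$ and $(\bx',F')$ be lifts with the same centre $\bz$ and with $d(\bx,\bx')\le2k$. Put $E=E(\bx,F)$, $E'=E(\bx',F')$ and $w=|E\setminus E'|=|E'\setminus E|$.
\begin{enumerate}[$(i)$]
\item If $\bx=\bx'$, then $F=F'$.
\item If $\bx\ne\bx'$, then $1\le w\le2k$, and there are at least $2w-2k$ exchanges.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Regard \eqref{eq_blocks} as a row of columns, with one column for each symbol of each $\ba_i$ and one for each block. A column is \emph{dirty} if it is a block, or if its symbol lies in a window of $F$ in $\bx$ or of $F'$ in $\bx'$. Otherwise it is \emph{clean}. Cutting along the maximal runs of at least $4L$ clean columns gives
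\[
\bx=\bg_0X_1\bg_1\cdots X_h\bg_h,\qquad \bx'=\bg_0X'_1\bg_1\cdots X'_h\bg_h .
\]
Here $|\bg_i|\ge4L$, except that $\bg_0$ and $\bg_h$ may be empty. Call $(X_i,X_i')$ the $i$-th \emph{piece}. Every block and every window lies within one piece.

Any $D/2$ or fewer consecutive columns span at most $D/2+2kt\le D-t$ symbols in either sequence. So they meet at most one window of $F$ and at most one of $F'$, and at most $2k+2t+2$ of them are dirty. If they lie in one piece, their number is therefore at most
\[
(2k+2t+2)+(2k+2t+3)(4L-1)<D/2 .
\]
Thus every piece has fewer than $D/2$ columns, and contains at most one move from each of $F$ and $F'$.

Let $Z_i$ and $Z_i'$ be $X_i$ and $X_i'$ after making these moves. Then
\[
\bz=\bg_0Z_1\bg_1\cdots Z_h\bg_h=\bg_0Z'_1\bg_1\cdots Z'_h\bg_h,
\qquad \big||Z_i|-|Z_i'|\big|\le2kt+2t=P .
\]
We show by induction that $Z_i=Z_i'$. Suppose this holds for all smaller indices. If $i<h$ and $|Z_i|\ne|Z_i'|$, then $\bg_i$ occurs in $\bz$ at two distinct positions at most $P$ apart. This contradicts the aperiodicity of $\bx$. If $i=h$, the total lengths give $|Z_i|=|Z_i'|$. In either case $Z_i=Z_i'$.

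Let $\be_i$ and $\be_i'$ be obtained from $\bz$ by replacing $Z_i$ with $X_i$ and with $X_i'$, respectively. Then $E=\{\be_i:X_i\ne Z_i\}$ and $E'=\{\be'_i:X'_i\ne Z_i\}$. The position of such a leaf lies in $Z_i$, so leaves from different pieces have positions more than $4L$ apart. A piece without blocks has $X_i=X_i'$ and contributes nothing to $E\triangle E'$. Since $\bz$ and $E$ determine the lift, this proves (i) and the bounds $1\le w\le2k$ in (ii).

Finally, each piece contributes at most two leaves to $E\triangle E'$. Its contribution exceeds the total weight of its blocks only if that weight is one and the contribution is two. Such a piece gives an exchange. Hence $2w$ is at most $2k$ plus the number of exchanges.
\end{IEEEproof}

\subsection{a sequence near another lift}
Fix $\bx\in\Sigma_q^n$ and a lift $(\bx',F')$ with centre $\bz'$ and $d(\bx,\bx')\le2k$. The $i$-th block in \eqref{eq_blocks} is \emph{crowded} if $\omega_i\ge2$, or $|\ba_{i-1}|<5D$, or $|\ba_i|<5D$. It is \emph{free} if it is not crowded and at least $2D$ symbols of $\bx'$ separate it from every window of $F'$. The \emph{defect} of $(\bx',F')$ is the total weight of the blocks that are not free.

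\begin{lemma}\label{lem_absorb}
There are a sequence $\by$, a spaced set $G$ on $\by$, and a set $U$ of at most $2k$ leaves of $\bz'$ with the following properties. The distance $d(\bx,\by)$ is at most the defect, $\by[G]=\bz'$, and $E(\by,G)$ is the disjoint union of $E(\bx',F')$ and $U$.
\end{lemma}
\begin{IEEEproof}
Obtain $\by$ from $\bx'$ by replacing $\bu_i'$ with $\bu_i$ in every free block. The bound on $d(\bx,\by)$ is immediate.

Consider a free block $(\bu,\bu')$, so that $|\bu|,|\bu'|\le t$. Let $\ba$ be the next $2D$ symbols of $\bx'$. The sequences $\bu\ba$ and $\bu'\ba$ first differ at an index $p\le L+t$. This is clear if $|\bu|=|\bu'|$. Otherwise, agreement at the indices $t+1,\ldots,t+L$ would give a substring of $\ba$ of length $L$ with a period at most $t$. Thus a move at position $p$ turns $\bu\ba$ into $\bu'\ba$, with a replacement of length $t+1+|\bu'|-|\bu|$.

Let $G$ consist of these new moves and the moves of $F'$, carried over to $\by$. Each new move starts within $L+t$ positions of its block. It is therefore at least $D$ positions from every other move and from both ends. A gap between consecutive old moves, or between an old move and an end, is unchanged unless it contains a free block. Hence $G$ is spaced, and $\by[G]=\bz'$. The old moves give the leaves $E(\bx',F')$, and we let $U$ be the set of leaves given by the new moves.
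\end{IEEEproof}

\begin{lemma}\label{lem_defect}
For every $\bx\in\Sigma_q^n$ and $J\ge0$, the number of lifts $(\bx',F')$ with $d(\bx,\bx')\le2k$ and defect greater than $J$ is $\lesssim Nn^{2k-sJ}$.
\end{lemma}
\begin{IEEEproof}
Fix the total weight $j_1$ of the crowded blocks and the number $j_2$ of blocks that are neither crowded nor free. The defect is $j_1+j_2$.

The weights and contents of the blocks have $2^{O(k)}$ choices. Split the blocks into chains at the factors $\ba_i$ of length at least $5D$. The shorter factors and their lengths have $D^{O(k)}$ choices. A chain joined to an end by a short factor is then located. Every other chain has at most $n+1$ positions, and has weight at least two if it contains a crowded block. So the number of choices for $\bx'$ is $\lesssim n^{2k-j_1/2}$.

Each of the $j_2$ blocks has a window of $F'$ within $2D$ symbols. These windows are distinct, since the blocks are at least $5D$ apart. The blocks and window positions have $D^{O(k)}$ choices. By Lemma~\ref{lem_count}(ii), there are $\lesssim Nn^{-sj_2}$ choices for $F'$. Now use $s\le1/2$ and sum over $j_1+j_2>J$.
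\end{IEEEproof}

\subsection{a BCH checksum}
A centre has length at most $2n$, so it has at most $2n(2t+1)q^{t+1}$ leaves. Let $\mathbb{F}$ be the smallest field of characteristic two with more elements than this, so $|\mathbb{F}|=\Theta(n)$. Let $1\le R\le2k$. For a centre $\bz$, choose a uniformly random injection $\iota$ from its leaves to $\mathbb{F}\setminus\{0\}$. For a set $E$ of leaves define
\[
\Syn_{\bz}(E)=\Big(\sum_{\be\in E}\iota(\be)^{2i-1}\Big)_{i=1}^{R}\in\mathbb{F}^R .
\]

\begin{lemma}\label{lem_bch}
Let $1\le|E\triangle E'|\le4k$. The probability that $\Syn_{\bz}(E)=\Syn_{\bz}(E')$ is zero if $|E\triangle E'|\le2R$, and is $\lesssim n^{-R}$ otherwise.
\end{lemma}
\begin{IEEEproof}
The first assertion is the BCH bound \cite{BC,Hoc}. Indeed, squaring shows that the first $2R$ power sums of $\iota(E\triangle E')$ would vanish, which is impossible by the Vandermonde determinant. In particular, distinct $R$-subsets of $\mathbb{F}\setminus\{0\}$ have distinct syndromes. For the second assertion, expose the labels of all but $R$ leaves of $E\triangle E'$. At most one $R$-set of labels completes the equality. So the probability is at most $R!/(|\mathbb{F}|-1-4k)^R$.
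\end{IEEEproof}

\subsection{a negatively correlated checksum}
Define the constants
\[
\delta=\frac1{20K},\qquad \beta=160^{-1/\delta},\qquad \alpha=\frac{\beta^2}{8\ln6}.
\]
For a positive integer $\ell$, put $Q=6^\ell$ and
\[
\cT=\Big\{(b_1,\ldots,b_\ell)\in\mathbb{Z}_6^\ell:\ \sum_{i=1}^\ell\cos(\pi b_i/3)\ge\beta\ell/2\Big\}.
\]
We use Hoeffding's inequality \cite{Hoeffding} in the following form. A sum of $\ell$ independent variables with values in $[-1,1]$ deviates from its mean by at least $\beta\ell/2$ in a given direction with probability at most $\exp(-\beta^2\ell/8)=Q^{-\alpha}$. Applied to a uniform element of $\mathbb{Z}_6^\ell$, it gives
\begin{equation}\label{eq_T}
|\cT|\le Q^{1-\alpha}.
\end{equation}

The next lemma is the key to the construction. It confines the checksum of unrelated leaves to $Q^{1-\alpha}$ values. Yet it separates sets with many exchanges as well as a uniform hash with $Q^{1-\alpha/4}$ values would.

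\begin{lemma}\label{lem_soft}
For every centre $\bz$ there is a random map $\phi_{\bz}$ from its leaves to $\mathbb{Z}_6^\ell$ with the following properties, where $\phi_{\bz}(E)=\sum_{\be\in E}\phi_{\bz}(\be)$.
\begin{enumerate}[$(i)$]
\item If $U$ consists of at most $2k$ leaves whose positions differ pairwise by more than $3L$, then $\PP(\phi_{\bz}(U)\notin\cT)\le Q^{-\alpha}$.
\item If $E$ and $E'$ have at least $2k(1-\delta/4)$ exchanges, then $\PP(\phi_{\bz}(E)=\phi_{\bz}(E'))\le Q^{-1+\alpha/4}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Put $\epsilon=1/(4K)$ and $\nu=1+\epsilon K=5/4$, and define $\lambda>0$ by $\exp(-k\lambda\nu)=\beta$. We list integer vectors $\tau$ indexed by types, each with a rate $\lambda_\tau$. Suppose the type $\xi$ has $d^-$ earlier neighbours and $d^+$ later ones, so $d^+\le K$ by Lemma~\ref{lem_types}. It contributes to the list:
\begin{itemize}
\item for each set $S$ of its earlier neighbours, the vector $\mathbf{1}_{\{\xi\}}-\mathbf{1}_S$, with rate $\lambda\epsilon^{|S|}(1-\epsilon)^{d^--|S|}$;
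\item one more copy of $\mathbf{1}_{\{\xi\}}$, with rate $\lambda\epsilon(K-d^+)$.
\end{itemize}
Write $\tau(\be)$ for the entry of $\tau$ at the type of $\be$, and $\tau(E)=\sum_{\be\in E}\tau(\be)$. Say that $\tau$ \emph{touches} $\be$ if $\tau(\be)\ne0$. The list has three properties.
\begin{enumerate}[(a)]
\item The vectors touching a given leaf have total rate $\lambda+\lambda\epsilon d^++\lambda\epsilon(K-d^+)=\lambda\nu$.
\item No vector touches two leaves whose positions differ by more than $3L$. Indeed, all types in $S$ lie at most $3L$ positions before $\xi$, by Lemma~\ref{lem_types}.
\item Let $d(\be,\be')=1$. The vectors touching both leaves with opposite signs have total rate $\lambda\epsilon$; they come from the later of the two types. Those touching both with equal signs have total rate at most $\lambda K\epsilon^2=\lambda\epsilon/4$; they come from common later neighbours.
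\end{enumerate}

Let $Y_\tau^+$ and $Y_\tau^-$ be mutually independent Poisson variables of mean $\lambda_\tau/2$, and set
\[
f(\be)=\sum_\tau(Y_\tau^+-Y_\tau^-)\tau(\be)\pmod 6 .
\]
The coordinates of $\phi_{\bz}$ are $\ell$ independent copies of $f$. For $a\in\mathbb{Z}_6$, the characteristic function of the Poisson distribution gives
\begin{equation}\label{eq_fourier}
\EE\exp\Big(\frac{\mathrm{i}\pi a}{3}\big(f(E)-f(E')\big)\Big)=\exp(-\Psi_a),\qquad
\Psi_a=\sum_\tau\lambda_\tau\Big(1-\cos\frac{\pi a(\tau(E)-\tau(E'))}{3}\Big).
\end{equation}

For (i), take $E=U$, $E'=\emptyset$ and $a=1$. By (a) and (b), $\Psi_1=|U|\lambda\nu/2\le k\lambda\nu$. Hence $\EE\cos(\pi f(U)/3)\ge\beta$, and Hoeffding's inequality proves (i).

For (ii), consider an exchange $\be,\be'$. By (b), a vector touching either of these leaves touches no other leaf of $E\triangle E'$. For such a vector, $\tau(E)-\tau(E')=\tau(\be)-\tau(\be')$. By (a) and (c), this difference is $\pm2$ for vectors of total rate $\lambda\epsilon$, and is $\pm1$ for vectors of total rate at least $\lambda(2\nu-5\epsilon/2)$. For $a\in\{1,5\}$, the exchange therefore contributes to $\Psi_a$ at least
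\[
\frac12\lambda\Big(2\nu-\frac{5\epsilon}2\Big)+\frac32\lambda\epsilon=\lambda\Big(\nu+\frac\epsilon4\Big)=\lambda\nu(1+\delta).
\]
For $a\in\{2,3,4\}$ it contributes at least $\frac32\lambda(2\nu-5\epsilon/2)$, which is larger. Different exchanges involve different vectors, and all terms of $\Psi_a$ are nonnegative. So for $a\ne0$,
\[
\exp(-\Psi_a)\le\beta^{2(1+\delta)(1-\delta/4)}\le\beta^{2+\delta}=\beta^2/160 .
\]
Averaging \eqref{eq_fourier} over $a$ gives $\PP(f(E)=f(E'))\le(1+\beta^2/32)/6$. The $\ell$-th power of this bound is at most $Q^{-1}\exp(\beta^2\ell/32)=Q^{-1+\alpha/4}$.
\end{IEEEproof}

\section{Codes Correcting Multiple Bursty/Localized Errors}\label{sec_code}
We now combine the two checksums with a random choice of centres.

\begin{IEEEproof}[Proof of Theorem~\ref{thm_main}]
For fixed $q,t,k$, there are codes correcting $k$ $t$-substring edits with redundancy $(2k-1)\log n+O(\log\log n)$. This is \cite[Theorem 1.2]{EnGad} for $k\ge2$, and is proved in \cite{YG} for $k=1$. It settles the finitely many cases $k<80K$, in which $ck<1$. Assume from now on that $k\ge80K=4/\delta$.

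\vspace{5pt}
\noindent\textbf{Step 1:} choosing the parameters.

Set
\[
g=\lfloor\delta k/4\rfloor,\qquad R=2k-g,\qquad \sigma=\frac{g}{1-\alpha/2},\qquad \eta=\alpha\sigma,\qquad \ell=\lceil\sigma\log_6n\rceil,
\]
\[
s=\frac{\eta}{16k},\qquad J=\frac\eta8,\qquad \theta=\frac{sJ}2=\frac{\eta^2}{256k}.
\]
Then $n^\sigma\le Q\le6n^\sigma$ and
\begin{equation}\label{eq_sum}
R+\sigma=2k+\eta/2 .
\end{equation}
Since $g\ge\delta k/8$, we have $\alpha\delta k/8\le\eta\le k$. Hence $\alpha\delta/128\le s\le1/16$, as Section~\ref{sec_aux} requires. Using $\beta^4=160^{-80K}\ge2^{-586K}$ and $K\ge15$, we also get
\begin{equation}\label{eq_theta}
2ck\le2^{-14}\alpha^2\delta^2k\le\theta\le\eta/256 .
\end{equation}

\vspace{5pt}
\noindent\textbf{Step 2:} selecting lifts at random.

For every centre $\bz$, choose the maps $\Syn_{\bz}$ and $\phi_{\bz}$ and uniform targets $a_{\bz}\in\mathbb{F}^R$ and $b_{\bz}\in\mathbb{Z}_6^\ell$. Declare $\bz$ \emph{active} with probability
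\[
\mu=\frac{|\mathbb{F}|^RQ\,n^{\theta-2k}}{N}.
\]
All these choices are independent. We have $\mu\le1$, because the numerator is $n^{O(k)}$ and $N\ge2^r\ge2^{\sqrt n}$. By \eqref{eq_sum},
\begin{equation}\label{eq_mu}
N\mu\lesssim n^{\eta/2+\theta}.
\end{equation}

A lift $(\bx,F)$ with centre $\bz$ is \emph{selected} if $\bz$ is active and
\[
\Syn_{\bz}(E(\bx,F))=a_{\bz},\qquad \phi_{\bz}(E(\bx,F))=b_{\bz}.
\]
Whatever the two maps are, this has probability exactly $n^{\theta-2k}/N$. A selected lift $(\bx,F)$ is \emph{spoiled} if some other selected lift $(\bx',F')$ has $d(\bx,\bx')\le2k$. The case $\bx'=\bx$ is included.

Fix a lift $(\bx,F)$ with centre $\bz$, and condition on its being selected. This does not change the joint distribution of $\Syn_{\bz}$, $\phi_{\bz}$ and the choices at the other centres. We show that the lift is spoiled with probability $o(1)$.

\vspace{5pt}
\noindent\textbf{Step 3:} conflicts with the same centre.

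By Lemma~\ref{lem_same}(i), each sequence has at most one lift with centre $\bz$. So there are $\lesssim n^{2k}$ other lifts $(\bx',F')$ to consider, and each has $\bx'\ne\bx$. Define $E,E',w$ as in that lemma. For $(\bx',F')$ to be selected, both checksums must agree on $E$ and $E'$.

If $w\le R$, this is impossible by Lemma~\ref{lem_bch}. If $w>R$, then Lemma~\ref{lem_same}(ii) gives at least $2R-2k=2k-2g\ge2k(1-\delta/4)$ exchanges. The two maps are independent. By Lemmas~\ref{lem_bch} and \ref{lem_soft}(ii) and by \eqref{eq_sum}, the probability of a conflict with the same centre is
\begin{equation}\label{eq_p1}
\lesssim n^{2k}\cdot n^{-R}\cdot n^{-\sigma+\eta/4}=n^{-\eta/4}.
\end{equation}

\vspace{5pt}
\noindent\textbf{Step 4:} conflicts with other centres.

Consider the lifts $(\bx',F')$ with centre $\bz'\ne\bz$ and $d(\bx,\bx')\le2k$. There are $\lesssim Nn^{2k}$ of them. To each, attach the triple $(\by,G,U)$ from Lemma~\ref{lem_absorb}, which does not depend on the random choices. If one of these lifts is selected, then one of the following three cases occurs.

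\emph{Case 1: its defect exceeds $J$.} By Lemma~\ref{lem_defect}, the probability that some such lift is selected is
\begin{equation}\label{eq_p2}
\lesssim Nn^{2k-sJ}\cdot\frac{n^{\theta-2k}}N=n^{-\theta}.
\end{equation}

\emph{Case 2: $\phi_{\bz'}(U)\notin\cT$.} Since $U\subseteq E(\by,G)$, Lemma~\ref{lem_soft}(i) applies to $U$. The event that a given lift is selected is independent of $\phi_{\bz'}$. So this case has probability
\begin{equation}\label{eq_p3}
\lesssim Nn^{2k}\cdot\frac{n^{\theta-2k}}N\cdot n^{-\eta}=n^{\theta-\eta}.
\end{equation}

\emph{Case 3: its defect is at most $J$ and $\phi_{\bz'}(U)\in\cT$.} Here we take a union bound over the pairs $(\by,G)$, which are far fewer than the lifts. As $(\bx',F')$ is selected, $\bz'=\by[G]$ is an active centre other than $\bz$, and
\[
\phi_{\bz'}(E(\by,G))-b_{\bz'}=\phi_{\bz'}(U)\in\cT .
\]
The left side is defined by $(\by,G)$ alone and is uniform on $\mathbb{Z}_6^\ell$. For a fixed pair $(\by,G)$, the probability that $\bz'$ is active and the left side lies in $\cT$ is $\mu|\cT|/Q\le\mu n^{-\eta}$, by \eqref{eq_T}.

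There are $\lesssim n^J$ choices for $\by$, since $d(\bx,\by)\le J$. As $r\le|G|\le r+2k$, Lemma~\ref{lem_count}(i) gives $\lesssim Nn^{2ks}$ choices for $G$. Now $J=2ks=\eta/8$, so by \eqref{eq_mu} this case has probability
\begin{equation}\label{eq_p4}
\lesssim n^{J+2ks}\cdot N\mu\cdot n^{-\eta}\lesssim n^{\theta-\eta/4}.
\end{equation}

\vspace{5pt}
\noindent\textbf{Step 5:} extracting the code.

By \eqref{eq_theta}, each of the bounds \eqref{eq_p1}--\eqref{eq_p4} is at most $n^{-\theta+o(k)}\le n^{-2ck+o(k)}=o(1)$. So a selected lift is spoiled with conditional probability at most $1/2$. There are at least $Nq^n/2$ lifts. Hence the expected number of selected lifts that are not spoiled is at least $q^nn^{\theta-2k}/4$.

Fix an outcome with at least this many, and let $\cC$ be the set of their sequences. These sequences have pairwise distance greater than $2k$. In particular they are distinct, and $\cC$ corrects $k$ edits. By \eqref{eq_theta},
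\[
\rho(\cC)\le(2k-\theta)\log n+2\le(2-c)k\log n
\]
for all sufficiently large $n$.
\end{IEEEproof}

\begin{corollary}
Fix $q\ge2$ and $t\ge1$, and put $c_t=2^{-600(2t+1)(3t+2)}$. For $k=n^{o(1)}$ and all sufficiently large $n$, there is a $q$-ary code of length $n$ and redundancy at most $(2-c_t)k\log n$ that corrects any $k$ errors, each of which is a burst of at most $t$ deletions, a burst of at most $t$ insertions, or a $t$-localized deletion.
\end{corollary}
\begin{IEEEproof}
Each of these errors either does nothing or is a length-changing $t$-substring edit. Apply Theorem~\ref{thm_main} in Model I.
\end{IEEEproof}

\begin{remark}
Removing the dependence of $c$ on $q$ and $t$ in Model II would have consequences for substitution errors. If $t\mid n$, a code for Model II is a $q^t$-ary code of length $n/t$ and Hamming distance at least $2k+1$. To our knowledge, the smallest published redundancy coefficient for this distance that holds for every fixed alphabet is $2k-2$, due to Yekhanin \cite{Yek}; see also \cite{YD}. An absolute constant $c$ would improve that bound for large $k$.
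\end{remark}

\section{Conclusion}\label{sec_con}
We have shown that bursts of deletions, localized deletions and substring edits of bounded length can be corrected with $(2-c)\log n$ redundant bits per error, where $c>0$ does not depend on the number of errors. Hence the GV bound does not give the asymptotic cost per error in any of these models.

The optimal cost per error lies between $\log n$ and $(2-c)\log n$, and determining it remains open. The exponential dependence of $c$ on $K$ comes from the choice of $\beta$ in Lemma~\ref{lem_soft}, so a better checksum would improve the constant directly. It would also be of interest to reach the bound with efficient encoding and decoding.

\end{document}
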